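# The Lévy transformation mixes at a polynomial rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lévy transformation $B\mapsto\int\operatorname{sgn}(B)\,dB$ of Wiener space loses memory at a polynomial rate, and no faster. We also find the exact order at which its iterates return to zero. The first $n$ iterates come within distance of order $1/n$ of zero at time 1, and their zeros leave gaps of order $n^{-2}$. The proof is self-contained and includes a new proof of exactness.

## 1. Introduction

Mayer-Wolf and Zakai [7, §4] study measure preserving transformations of Wiener space written as divergences $\delta R$ of adapted random isometries. Üstünel and Zakai [11] treated the ergodic theory of such rotations in special cases. The basic example in which $R$ depends on the path is the Lévy transformation
$$(TB)_t=\int_0^t\operatorname{sgn}(B_s)\,dB_s=|B_t|-L_t ,$$
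where $L$ is the local time at zero. Let $(\mathcal F_t)$ be the filtration of $B$, and put
$$B^n=T^nB,\qquad \mathcal B_n=\sigma(B^n),\qquad h^n_t=\prod_{k<n}\operatorname{sgn}B^k_t,\qquad Z_n(t)=\min_{k<n}|B^k_t| .$$
Thus $dB^n=h^n\,dB$. We set $Z_0(t)=\infty$ and $Z_n=Z_n(1)$. Let $g_k$ be the last zero of $B^k$ before time 1, and let $G_n=1-\max_{k<n}g_k$.

### Previous results

The ergodicity of $T$ was a long-standing problem, recorded by Revuz and Yor [10].

* Dubins and Smorodinsky [3] proved that a discrete analogue is Bernoulli. Dubins, Émery and Yor [2] related the question to the structure of continuous martingales.
* Malric proved that $G_n\to0$ [5] and that almost every orbit is dense [6]; see also Brossard and Leuridan [1].
* Prokaj [8, 9] gave sufficient conditions for mixing and exactness. Among them are the estimates $\mathbb EZ_n=O(1/n)$ and $\mathbb E\nu(x)=O(1/x)$, where $\nu(x)=\min\{n:Z_n<x\}$. He left these as hypotheses.
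* The strongest result to date is Ling's theorem [4] (November 2026) that $T$ is exact: $\bigcap_n\mathcal B_n$ is trivial. It is deduced from a qualitative criterion of Prokaj and gives no rate.

To my knowledge, neither a rate of mixing nor Prokaj's two estimates have been proved before.

### New results

Lipschitz constants of functionals on $C[0,1]$ refer to the supremum norm. Define
$$\alpha(n)=\sup\big\{\|\mathbb E[F(B)\mid\mathcal B_n]-\mathbb EF(B)\|_2:\ F\text{ is 1-Lipschitz}\big\}.$$

**Theorem 1 (polynomial mixing).** There are $c,C,\gamma>0$ such that for all $n\ge1$,
$$c\,n^{-1}\le\alpha(n)\le C\,n^{-\gamma}.$$
Moreover, if $0\le s<t$ and $v$ is $\mathcal F_s$-measurable with $|v|\le1$, then
$$\|\mathbb E[v\,h^n_t\mid\mathcal B_n]\|_2\le C\big(n\sqrt{1-s/t}\,\big)^{-\gamma}.\tag{1}$$

In particular, $|\operatorname{Cov}(F,U\circ T^n)|\le Cn^{-\gamma}\operatorname{Lip}(F)\|U\|_2$ for every $U\in L^2$. Exactness follows by scaling and density. The scale in (1) is optimal, since $h^n_s=h^n_t$ with probability at least $1-n\sqrt{1-s/t}$.

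**Theorem 2 (sharp recurrence).** For every $p\ge1$,
$$\sup_{n\ge1}\ \mathbb E\big[(nZ_n)^p+(n^2G_n)^p\big]<\infty .$$
Conversely, $\mathbb P(nZ_n\le\varepsilon)\le\varepsilon$ and $\mathbb P(n^2G_n\le\varepsilon^2)\le\varepsilon$. Hence
$$\mathbb EZ_n\asymp n^{-1},\qquad \mathbb EG_n\asymp n^{-2},\qquad \mathbb E\nu(x)\asymp x^{-1}\quad(0<x\le1).$$
Almost surely, the longest subinterval of $[0,1]$ containing no zero of $B^0,\dots,B^{n-1}$ has length $n^{-2+o(1)}$.

**Theorem 3 (concentration of ergodic averages).** For every $p\ge1$ there are $\delta>0$ and $n_0$ such that, for all 1-Lipschitz $F$ and $n\ge n_0$,
$$\mathbb P\Big(\Big|\frac1n\sum_{k<n}F(T^kB)-\mathbb EF(B)\Big|>n^{-\delta}\Big)\le n^{-p}.$$

We do not determine the best exponent $\gamma$, nor whether $T$ is Bernoulli.

### Method

The alternating extrema of the iterates evolve as a stack (§2). Reading the iteration backwards, the excursion signs prevent long chains of nearly equal entries (§3). This forces zeros close to time 1 (§4), and then a zero after which the path can be reflected without changing any other sign (§5). The Clark–Ocone formula turns this symmetry into the theorems (§§6–8).

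Reading the iteration backwards is the method of [1, 6]. Reflection after an isolated zero, and the use of gaps in the sequence $(Z_n)$, are due to Prokaj [8]. Records of the iterates are also central in [4]. We use no result of those papers, only standard facts about Brownian motion [10].

## 2. The stack of turning times

We call the index $k$ a *level*. We use the following facts.

**(a)** Each $B^k$ is an $(\mathcal F_t)$-Brownian motion, so conditional estimates for $B$ given $\mathcal F_s$ also apply to $B^k$. Since $T$ commutes with Brownian scaling, statements at time 1 transfer to any time $t>0$.

**(b)** We have $|B^k_t|=B^{k+1}_t-\min_{s\le t}B^{k+1}_s$, so $\mathcal B_{k+1}=\sigma(|B^k|)$. Given $\mathcal B_{k+1}$, the signs of the excursions of $B^k$ are independent fair coins.

**(c)** If $B^i,\dots,B^{k-1}$ have no zero in the interior of an interval, then on that interval each of $B^i,\dots,B^k$ equals $\pm B^i$ plus a constant. In particular, if $|B-B_t|<Z_k(t)$ on an interval containing $t$, then by induction none of $B^0,\dots,B^{k-1}$ vanishes there.

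Write $\operatorname{osc}(w,s)$ for the length of the interval $w([s,1])$. Put
$$X_k=|B^k_1|,\qquad H_k=\operatorname{osc}(B^k,g_k)=\max_{[g_k,1]}|B^k| .$$
The variables $g_k,X_k,H_k$ are $\mathcal B_{k+1}$-measurable. For $0<\rho\le1$,
$$\mathbb P(g_k\ge1-\rho^2)=\tfrac2\pi\arcsin\rho\le\rho,\qquad \mathbb P(X_k\le\rho)\le\rho.\tag{2}$$

Almost surely each path $w=B^k$ has the following properties. Its local extreme values are distinct and nonzero, and $w_1$ is interior to $w([s,1])$ for every $s<1$.

Call $s<1$ *extremal* if $w_s$ is an endpoint of $w([s,1])$. The other endpoint is then attained at a unique time $\phi(s)\in(s,1)$, which is again extremal. Let $\theta$ be the time of the minimum of $w$ on $[0,1]$. The set of *turning times* of level $k$ is
$$\Theta_k=\{\theta,\phi(\theta),\phi^2(\theta),\dots\}.$$
These times increase to 1. They are local extrema, so $g_k\notin\Theta_k$.

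If $s$ is extremal, then $\phi(s)$ is the first turning time after $s$. Indeed, that turning time is the unique maximum or minimum point of $w$ on an interval containing $[s,1]$.

Now $g_k$ is extremal for $B^k$ and is the minimum point of $B^{k+1}$. On $[g_k,1]$ these two paths agree up to a sign and a constant. This proves the stack identity
$$\Theta_{k+1}=\{g_k\}\cup\big(\Theta_k\cap(g_k,1)\big).$$

Write $j\prec k$ if $j<k$ and $g_l<g_j$ for all $j<l<k$. Induction gives, for $i<k$,
$$\Theta_k=\{g_j:\ i\le j\prec k\}\ \cup\ \Big(\Theta_i\cap\big(\max_{i\le j<k}g_j,\,1\big)\Big).\tag{3}$$

**Moves.** Let $\theta^0_k$ be the first point of $\Theta_k$ after $g_k$. Let $\theta^1_k>\theta^2_k>\cdots$ be its finitely many points before $g_k$. For $r\ge0$, define $\pi_r(k)$ as the largest $j<k$ with $g_j\ge\theta^r_k$, provided $\theta_k^r$ and such a $j$ exist.

If $\pi_r(k)=j$, then $j\prec k$, and (3) with $i=j$ shows that $g_j=\theta^r_k$. Conversely, these two properties imply $\pi_r(k)=j$. By definition,
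$$\{\pi_r(k)=j\}\in\mathcal B_{j+1}.\tag{4}$$

**Records.** A level $v\ge i$ is a *time record from $i$* if $g_v>g_j$ for all $i\le j<v$.

Every level $j>v$ before the next time record has $g_j<g_v$. Indeed, the first tie would give $v\prec j$ and hence $g_j\in\Theta_j$. Thus consecutive time records $v<v'$ from $i$ satisfy $v\prec v'$, and (3) gives
$$v=\pi_r(v'),\qquad r=1+\#\big(\Theta_i\cap(g_v,g_{v'})\big).\tag{5}$$
Also, by (c), $H_v=\operatorname{osc}(B^i,g_v)$ and $X_v=|B^i_1-B^i_{g_v}|$.

## 3. Chains are short

Let $\epsilon_k$ be the sign of $B^k$ at the last time before $g_k$ at which $|B^k|=H_k$. If there is no such time, set $\epsilon_k=1$. By (b), the $\mathcal B_k$-measurable variable
$$\xi_k=\epsilon_k\operatorname{sgn}B^k_1$$
is a fair coin given $\mathcal B_{k+1}$.

**Lemma 4.** If $\xi_k=-1$ and $j=\pi_1(k)$ exists, then $H_j\ge2H_k$ and $X_j\ge2X_k$.

*Proof.* Let $w=\operatorname{sgn}(B^k_1)B^k$. Its maximum on $[g_k,1]$ is $H_k$, attained at $\theta^0_k$.

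Suppose $|B^k|<H_k$ before $g_k$. Then $\xi_k=-1$ forces $B^k_1<0$, so $\theta^0_k$ is the minimum point of $B^k$ on $[0,1]$. This contradicts the existence of $\theta^1_k$.

So there is a last time $s<g_k$ with $|w_s|=H_k$, and $w_s=-H_k$. This time is extremal, with $\phi(s)=\theta^0_k$. Hence $g_j=\theta^1_k\le s$. Since $\phi(g_j)=\theta_k^0$, the minimum of $w$ on $[g_j,1]$ is attained at $g_j$. Therefore $w_{g_j}\le-H_k$. As $j\prec k$, (c) gives
$$H_j=H_k-w_{g_j}\ge2H_k,\qquad X_j=X_k-w_{g_j}\ge2X_k.\qquad\square$$

A *chain* of length $\ell\ge0$ is a sequence $k_0>\dots>k_\ell$ with $k_{i+1}=\pi_{r_i}(k_i)$. It is determined by its start $k_0$ and its *word* $(r_0,\dots,r_{\ell-1})$. Its *cost* is
$$\sum_{i<\ell}|r_i-1|+\#\{i<\ell:\ r_i=1,\ \xi_{k_i}=-1\}.$$

Let $\mathcal R(n,\rho,u)$ be the following event: every chain starting at a level $k<n$ with $g_k\ge1-\rho^2$ or $X_k\le\rho$ satisfies
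$$\text{length}\le10\cdot\text{cost}+4u.\tag{6}$$

**Lemma 5.** For $u>0$ and $0<\rho\le1$, we have $\mathbb P(\mathcal R(n,\rho,u)^c)\le18\,n\rho\,e^{-u}$.

*Proof.* Put $\lambda=1/16$, and fix a start $k$ and a word. By (4), the event $\{k_i=j\}$ belongs to $\mathcal B_{j+1}$. On this event, the coins met earlier in the chain are $\mathcal B_{j+1}$-measurable, while $\xi_j$ is fair.

Successive conditioning therefore bounds $\mathbb E[\lambda^{\rm cost};\text{ the chain exists}\mid\mathcal B_{k+1}]$ by a product over the letters of the word. The factor is $(1+\lambda)/2$ for $r=1$, and $\lambda^{|r-1|}$ otherwise. Summed over $r\ge0$, these factors give $\frac{17}{32}+\frac1{16}+\frac1{15}<\frac23$. Hence
$$\mathbb E\Big[\sum_{\text{chains from }k}(4/3)^{\rm length}\lambda^{\rm cost}\ \Big|\ \mathcal B_{k+1}\Big]\le\sum_{\ell\ge0}(8/9)^\ell=9.$$
A chain violating (6) contributes at least $e^u$, since $(4/3)^{10}>16$ and $(4/3)^4>e$. Apply Markov's inequality and sum over $k$, using (2). $\square$

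**Lemma 6.** Let $0<\rho\le1$ and $0<\eta\le\frac12$, and put $s=1-\rho^2$, $t=1-\eta^2\rho^2$. There is a function $A_i$ of the increments of $B^i$ on $[s,1]$ with the following properties.

1. $\#(\Theta_i\cap[s,t])\le A_i$.
2. Consecutive time records $v$ from $i$ with $g_v\in[s,t]$, read in decreasing order, form a chain of cost at most $A_i$. All its letters are at least 1.
3. For every $q\ge1$ there is $C_q\ge1$, depending only on $q$, such that
$$\mathbb Ee^{qA_i}\le\eta^{-C_q},\qquad \mathbb E[e^{qA_i};\,g_i\ge s]\le\rho\,\eta^{-C_q}.$$

*Proof.* Let $W_r=(B^i_{1-\rho^2r}-B^i_1)/\rho$ for $r\le1$, and continue $W$ independently as a Brownian motion. Let $\tau_0$ be the first time $r\ge\eta^2$ at which $W_r$ is an endpoint of $W([0,r])$. Let $\tau_{j+1}$ be the first time after $\tau_j$ at which $W$ hits the other endpoint of $W([0,\tau_j])$. Put
$$N=\#\{j:\tau_j\le1\},\qquad Q=\frac{\operatorname{osc}(B^i,s)}{\operatorname{osc}(B^i,t)},\qquad A_i=N+\log_2Q .$$

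At the times corresponding to successive turning times, $W$ is at alternate ends of its range. So $\#(\Theta_i\cap[s,t])\le N$, which gives 1. Assertion 2 follows from (5) and Lemma 4, because $H$ is monotone along the chain and can double at most $\log_2Q$ times.

Let $R_j$ be the length of $W([0,\tau_j])$. By gambler's ruin, the ratios $R_j/R_{j+1}$ are independent and uniform on $(0,1)$. The Brownian range has all positive and negative moments, so $\mathbb EQ^{2b}\le C_b\eta^{-2b}$ for $b>0$. Therefore
$$\mathbb P(N>j)\le\mathbb P(QR_0/R_j\ge1)\le\mathbb E(QR_0/R_j)^b\le C_b\,\eta^{-b}(1+2b)^{-j/2}.$$
Taking $b$ large and using Cauchy–Schwarz gives the first bound in 3.

The second bound follows from the first if $\rho>\frac12$. If $\rho\le\frac12$, then $B^i_s$ has density at most 1 and is independent of the later increments. Given those increments, the probability of $g_i\ge s$ is thus at most $\operatorname{osc}(B^i,s)$, whose $L^2$ norm is $O(\rho)$. Apply Cauchy–Schwarz again. $\square$

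## 4. Many zeros force a late zero

**Proposition 7.** For every $p\ge1$ there are $\kappa\in(0,1]$ and $K_*$ with the following property. Let $0<\rho\le1$ and $K\ge\max(n\rho,K_*)$. With probability at least $1-K^{-p}$, every interval of levels in $[0,n)$ that contains at least $K^{1/2}$ levels with $g_k\ge1-\rho^2$ also contains a level with $g_k\ge1-\rho^2K^{-2\kappa}$.

*Proof.* Put $b=4p+18$. Consider the words of length at most $b\log K$ with all $r_i\ge1$ and $\sum(r_i-1)\le\varepsilon\log K$. For any $z\in(0,1)$, their number is at most
$$(1+b\log K)\,z^{-\varepsilon\log K}(1-z)^{-b\log K}.$$
Choose $z$, and then $\varepsilon\le1$, so small that this is at most $(1+b\log K)K^{1/4}$.

Apply Lemma 6 with $q=(p+3)/\varepsilon$, $\kappa=1/C_q$ and $\eta=K^{-\kappa}$. Call a level $i<n$ *touching* if $g_i\ge s=1-\rho^2$. By Lemmas 5 and 6, outside an event of probability $19K^{-p-1}$, every touching level has $A_i\le\varepsilon\log K$, and $\mathcal R(n,\rho,(p+2)\log K)$ holds. Assume both.

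Let $I$ be an interval of levels in which every $g_k$ is less than $t=1-\eta^2\rho^2$. For a touching $i\in I$, let $v(i)$ be the last time record from $i$ in $I$. The chain of records from $v(i)$ down to $i$ has cost at most $\varepsilon\log K$. By (6), its length is at most $b\log K$. So its word is one of those counted above, and this word together with $v(i)$ determines $i$.

Let $w$ be the last touching level in $I$. Either $v(i)=w$, or $v(i)\prec w$ and so $g_{v(i)}\in\Theta_w\cap[s,t]$. Thus $v(i)$ takes at most $1+\log K$ values. The number of touching levels in $I$ is therefore at most
$$(1+\log K)(1+b\log K)K^{1/4},$$
which is less than $K^{1/2}$ for large $K$. $\square$

## 5. Free levels

Call a level $k$ *free* if $Z_k(g_k)>2H_k$. Let $E(n,s)$ be the event that some level $k<n$ with $g_k>s$ is free.

**Lemma 8.** If $s<1$ and $v$ is bounded and $\mathcal F_s$-measurable, then
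$$\mathbb E[v\,h^n_1\mathbf 1_{E(n,s)}\mid\mathcal B_n]=0.$$

*Proof.* The increments of $B^n$ after time 1 are independent of $\mathcal F_1$, so we may restrict all paths to $[0,1]$. We define local time pathwise as an occupation density. Then $Tw$ on $[0,t]$ depends only on $|w|$ on $[0,t]$.

Suppose $k$ is free. After $g_k$, and until one of them vanishes, the lower levels move by at most $H_k$, by (c). So none of them vanishes on $[g_k,1]$, and $g_j<g_k$ for all $j<k$. Hence $E(n,s)$ is the disjoint union of the events
$$E_k=\{k\text{ is the largest free level below }n,\text{ and }g_k>s\}.$$

On $E_k$, let $\tilde B=B$ on $[0,g_k]$ and $\tilde B=2B_{g_k}-B$ on $[g_k,1]$. By induction on $j\le k$, the increments of $\tilde B^j$ after $g_k$ are the negatives of those of $B^j$. For $j<k$, both paths stay larger than $H_k$ in absolute value on $[g_k,1]$. Therefore
$$|\tilde B^k|=|B^k|,\qquad \tilde B^l=B^l\ \ (l>k),\qquad \tilde h^n_1=-h^n_1,\qquad \tilde v=v,$$
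and every $g_j$ is unchanged.

For $l\ge k$, the value $Z_l(g_l)$ is also unchanged. This is clear if $g_l\le g_k$. If $g_l>g_k$, the levels below $k$ do not attain the minimum for either path, because $|B^k_{g_l}|\le H_k$. Thus the same levels $l\ge k$ are free for both paths, and $\tilde B\in E_k$.

It remains to check that this involution preserves measure. Partition $E_k$ according to the first rational $q$, in a fixed enumeration, with $\max(s,g_0,\dots,g_{k-1})<q<g_k$. Each piece is invariant. On such a piece, the involution reflects the last excursion of $B|_{[q,1]}$ away from the $\mathcal F_q$-measurable value $B_q-h^k_qB^k_q$. That operation preserves Wiener measure. $\square$

The next proposition shows that a late zero forces a free level.

**Proposition 9.** For every $a\ge1$ there are $c,C>0$ such that, for all $n,m\ge1$, $0<\rho\le1$ and $s=1-\rho^2$,
$$\mathbb P\big(E(n,s)^c\cap\{G_n\le4^{-m}\rho^2\}\cap\mathcal R(n,\rho,am)\ \big|\ \mathcal F_s\big)\le Ce^{-cm}.$$

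*Proof.* We may assume that $m$ is large in terms of $a$. Put
$$\eta=2^{-m},\qquad\rho_j=2^{-j}\rho,\qquad t_j=1-\rho_j^2,\qquad I=[\eta^{3/4}\rho,\ \eta^{1/4}\rho].$$
There are absolute constants $C_0,L\ge1$ such that the following hold outside an event that is independent of $\mathcal F_s$ and has probability $O(\eta^{1/4})$:

1. $A_0\le C_0m$.
2. On $(s,1]$, the path $B-B_1$ takes values above $\max I$ and below $-\max I$. Also $\operatorname{osc}(B,t_m)<\min I$.
3. $\operatorname{osc}(B,t_j)\le L\rho_j$ for all but at most $m/8$ indices $0\le j<m$.

Property 1 follows from Lemma 6, and 2 from the reflection principle. For 3, let $\omega_j$ be the oscillation of $B$ on $[t_j,t_{j+1}]$ divided by $\rho_j$. These variables are i.i.d. with Gaussian tails, and
$$\sum_{j<m}\operatorname{osc}(B,t_j)/\rho_j\le\sum_{j<m}\sum_{d\ge0}2^{-d}\omega_{j+d}.$$
On the right, each $\omega_j$ has coefficient at most 2, and the coefficients sum to $2m$. So the exponential of the sum has mean at most $(\mathbb Ee^{2\omega_0})^m$, and Markov's inequality gives 3.

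In Steps 1 and 2 we assume 1–3, $G_n\le\eta^2\rho^2$ and $\mathcal R(n,\rho,am)$. Call $k$ a *space record* if $X_k<Z_k$. Let $\Sigma$ be the set of space records with $X_k\in I$.

**Step 1: $\#\Sigma\le C_1m$, where $C_1$ depends only on $a$.**

Let $v_0<\dots<v_R<n$ be the consecutive time records from 0, beginning with the first whose last zero is at least $s$ and ending with the first whose last zero is at least $t_m$. By 2 and (c), we have $X_k>\max I$ for $k<v_0$, and $X_{v_R}<\min I$. Hence $\Sigma\subset[v_0,v_R)$, and we may assume $\Sigma\neq\emptyset$.

The chain $v_{R-1},\dots,v_0$ has cost at most $C_0m$. By (6),
$$R\le1+(10C_0+4a)m.\tag{7}$$

Consider the levels strictly between $v=v_i$ and $v'=v_{i+1}$, if there are any. Let $w_0<\dots<w_b$ be the time records from $v+1$ among them. All these levels have their last zero before $g_v=\min\Theta_{v+1}$. Writing $v=\pi_r(v')$, we get from (3) and (5)
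$$w_b=\pi_{r+1}(v'),\qquad w_e=\pi_1(w_{e+1}),\qquad v=\pi_0(w_e).\tag{8}$$

We claim that the space records strictly between $v$ and $v'$ form a final segment of $w_0,\dots,w_b$. To see this, put
$$\beta^k=h^k_1(B^k-B^k_1),\qquad y_k=-h^k_1B^k_1 .$$
Then $\beta^{k+1}=\beta^k$ on $[g_k,1]$, $|y_k|=X_k$, and $B^k$ vanishes exactly where $\beta^k=y_k$.

The value $y_v$ is a global extreme value of $\beta^{v+1}$, attained only at $g_v$. So $\beta^{v+1}([g_{w_e},1])$ is the interval with endpoints $y_v$ and $y_{w_e}$, and 0 is in its interior. These intervals are nested and $\beta^{v+1}\ne y_{w_e}$ after $g_{w_e}$, so $X_{w_e}$ strictly decreases with $e$.

Now take any other $k\in(v,v')$, and let $w_e$ be the last of the $w$'s before $k$. On $(g_{w_e},1]$ we have $\beta^k=\beta^{v+1}$, and this path avoids $y_k$. Hence $X_k\ge\min(X_v,X_{w_e})$, so $k$ is not a space record. The claim follows.

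List in decreasing order all elements of $\Sigma$ together with all $v_i\le\max\Sigma$. By (8) and the claim, this list is a chain. We bound its cost.

* The moves between consecutive $v_i$ would cost at most $C_0m$ in total.
* Entering and leaving each group of $w$'s adds at most 2.
* Each move between two $w$'s that has nonzero cost at least doubles $X$, by Lemma 4. Since $X$ is monotone on $\Sigma$ with values in $I$, there are at most $m/2$ such moves.

The total cost is at most $C_0m+2R+m/2$. The chain starts at a level with $X\le\rho$, so (6) and (7) complete Step 1.

**Step 2: many scales have a gap.**

Put $M=4(8C_1+1)(2L+1)$. Call $j\in[1,m)$ *open* if some $k<n$ satisfies
$$|B^k_{t_j}|\le M\rho_j,\qquad Z_k(t_j)\ge|B^k_{t_j}|+\rho_j.\tag{9}$$
This event belongs to $\mathcal F_{t_j}$. We show that at least $m/5$ indices are open.

The disjoint intervals $(M\rho_j/4,M\rho_j/2)$ lie in $I$ for at least $m/2-2$ indices $j\in[1,m)$. Discard those that contain more than $8C_1$ of the values $X_k$, $k\in\Sigma$, and those that violate the bound in 3. At least $m/5$ indices remain.

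For each remaining $j$, the interval has a subinterval $(x,x')$ of length at least $(2L+1)\rho_j$ that contains no space record value. The first level $k$ with $X_k\le x$ satisfies $k\le v_R<n$ and $Z_k\ge x'$. Since $\operatorname{osc}(B,t_j)\le L\rho_j$, (c) gives
$$|B^k_{t_j}|\le x+L\rho_j,\qquad Z_k(t_j)\ge x'-L\rho_j.$$
So $j$ is open.

**Step 3: each gap gives a chance of a free level.**

At an open index $j$, take the least $k$ satisfying (9) and run the following trial. Let $\tau$ be the first time after $t_j$ with $|B_\tau-B_{t_j}|=|B^k_{t_j}|$. By (c), $Z_k(\tau)\ge\rho_j$. Given $\mathcal F_{t_j}$ and $\tau$, we have $B^k_\tau=0$ with probability $\frac12$.

Unless $\tau\le t_{j+1}$ and $B^k_\tau=0$, the trial fails at time $t_{j+1}$. Otherwise, let $\zeta$ be the first time after $\tau$ with $|B_\zeta-B_\tau|=\rho_j/2$. The trial fails at time $\zeta$ if $\zeta\le1$, and succeeds if $\zeta>1$.

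On success, (c) gives $g_k\ge\tau>s$ and $Z_k(g_k)=Z_k(\tau)\ge\rho_j>2H_k$. So $E(n,s)$ occurs. By scaling, the conditional probability of success given $\mathcal F_{t_j}$ is at least a constant $c(M)>0$.

On failure, let $D\ge1$ be the least integer such that the failure has occurred by time $t_{j+D}$. The variable $(\zeta-\tau)/\rho_j^2$ is independent of $\mathcal F_\tau$ and has a bounded density. Hence $\mathbb P(\text{failure},\,D>d\mid\mathcal F_{t_j})\le C4^{-d}$. So for some $\lambda=\lambda(M)>0$,
$$\mathbb E[e^{\lambda D};\text{ failure}\mid\mathcal F_{t_j}]\le1.$$

Start at the first open index. After a failure, resume at the first open index that is at least $j+D$. If $E(n,s)$ does not occur, every trial fails, and the sum of the $D$'s is at least the number of open indices. Successive conditioning and Markov's inequality give
$$\mathbb P\big(E(n,s)^c,\text{ at least }m/5\text{ indices are open}\mid\mathcal F_s\big)\le e^{-\lambda m/5}.$$
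With Step 2, this proves the proposition. $\square$

## 6. Concentration and the proof of Theorem 3

By piecewise linear interpolation and mollification, every 1-Lipschitz functional is an $L^2$ limit of functionals
$$F(w)=f(w_{s_1},\dots,w_{s_d}),\qquad f\text{ smooth},\qquad\sum_i|\partial_if|\le1 .$$
It suffices to prove our upper bounds for these. Put $D_tF=\sum_i\partial_if\,\mathbf 1_{t<s_i}$. The Clark–Ocone formula gives
$$F(B^k)=\mathbb EF+\int_0^1u^k_th^k_t\,dB_t,\qquad u^k_t=\mathbb E[D_tF(B^k)\mid\mathcal F_t],\qquad|u^k_t|\le1.$$

Given a lag $\tau>0$, let $\bar u^k_t=\mathbb E[u^k_t\mid\mathcal F_{t-\tau}]$. For $0\le r\le1-\tau$,
$$\mathbb E\Big[\int_{r+\tau}^1(u^k_t-\bar u^k_t)^2\,dt\ \Big|\ \mathcal F_r\Big]\le3\tau.\tag{10}$$
Indeed, the conditional mean of the integrand equals that of $(u^k_t)^2-(\bar u^k_t)^2$. This is at most the conditional mean of
$$(u^k_t)^2-(u^k_{t-\tau})^2+2|D_tF(B^k)-D_{t-\tau}F(B^k)|.$$
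On integration, the first difference telescopes to at most $\tau$, and the last term contributes at most $2\tau$.

**Proposition 10.** For every $p\ge1$ there are $\delta\in(0,\frac1{40}]$ and $K_*$ with the following property. Let $0<\rho\le1$, $s=1-\rho^2$ and $K=n\rho\ge K_*$. Let $\Lambda\subset[0,n)$ be an $\mathcal F_s$-measurable set of at most $K^{1+\delta}$ levels, each of which has a zero in $[1-\rho^2K^{2\delta},s]\cap[0,s]$. Then for every 1-Lipschitz $F$,
$$\mathbb P\Big(\Big|\sum_{k\in\Lambda}\big(F(B^k)-\mathbb E[F(B^k)\mid\mathcal F_s]\big)\Big|>\rho K^{1-\delta}\Big)\le K^{-p}.$$

Theorem 3 is the case $\rho=1$, $\Lambda=[0,n)$.

*Proof.* The sum equals $\int_s^1Y_t\,dB_t$, where $Y_t=\sum_{k\in\Lambda}h^k_tu^k_t$. We bound its quadratic variation.

Let $\kappa$ be given by Proposition 7 for the exponent $p+3$, and assume $\delta\le\kappa/2$. Put
$$\rho_1=\min(1,\rho K^\delta),\qquad\rho_2=\rho K^{-\kappa/2},\qquad\tau=\rho_2^2,\qquad m=\lfloor\tfrac\kappa2\log_2K\rfloor .$$

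Fix $t\in[s+\tau,1]$ and rescale time so that $t$ becomes 1. In the rescaled paths, every $k\in\Lambda$ has $g_k\ge1-\rho_1^2$. Let $\Omega_t$ be the intersection of two events for these paths:

* the event of Proposition 7, with $\rho_1$ and $K^{3/2}$ in place of $\rho$ and $K$;
* the event $\mathcal R(n,\rho_2,(p+4)\log K)$.

Then $\mathbb P(\Omega_t^c)\le19K^{-p-3}$.

Call $i<l$ *separated* if $[i,l)$ contains at least $K^{3/4}$ elements of $\Lambda$. On $\Omega_t$, such an interval contains a level with
$$1-g_k\le\rho_1^2K^{-3\kappa}\le4^{-m}\rho_2^2.$$
Apply Lemma 8 and Proposition 9 to the rescaled $B^i$, with $l-i$ levels and $a=a(p)$. Return to the original time and note that $s\le t-\tau\le t(1-\rho_2^2)$. For separated pairs we obtain
$$\big|\mathbb E[h^i_th^l_t\mid\mathcal F_{t-\tau}]\big|\le CK^{-c}+\mathbb P(\Omega_t^c\mid\mathcal F_{t-\tau}).\tag{11}$$
Here $c$ and $C$ depend only on $p$. We now fix $\delta=\frac1{10}\min(c,\kappa,\frac14)$.

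Let $\Omega'_t=\{\mathbb P(\Omega_t^c\mid\mathcal F_{t-\tau})\le1/K\}$. Its complement has probability at most $19K^{-p-2}$. For $t<s+\tau$, let $\Omega_t'$ be the whole space.

At most $3K^{3/4}|\Lambda|$ ordered pairs in $\Lambda$ are not separated. So on $\Omega'_t$, (11) gives
$$\mathbb E\Big[\Big(\sum_{k\in\Lambda}h^k_t\bar u^k_t\Big)^2\ \Big|\ \mathcal F_{t-\tau}\Big]\le CK^{2-8\delta}\qquad(t\ge s+\tau).$$
Combine this with (10), and use $|Y_t|\le|\Lambda|$ on $[r,r+\tau]$. For every $r\in[s,1]$ we get
$$\mathbb E\Big[\int_r^1Y_t^2\mathbf 1_{\Omega'_t}\,dt\ \Big|\ \mathcal F_r\Big]\le7\tau|\Lambda|^2+C\rho^2K^{2-8\delta}\le C'\rho^2K^{2-8\delta}.$$

Let $V=\int_s^1Y_t^2\mathbf 1_{\Omega'_t}dt$. Write $V^q$ as an ordered multiple integral and condition successively. This gives $\mathbb EV^q\le q!\,(C'\rho^2K^{2-8\delta})^q$ for every integer $q\ge1$. Taking $q$ large, we find
$$\mathbb P(V>\rho^2K^{2-4\delta})=O(K^{-p-1}).$$
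The same bound holds for $\int_s^1Y_t^2\,dt-V$, since its mean is at most $19\rho^2K^{2\delta-p}$.

Thus the quadratic variation exceeds $2\rho^2K^{2-4\delta}$ with probability $O(K^{-p-1})$. By the exponential martingale inequality, the probability in the statement is at most $O(K^{-p-1})+2\exp(-K^{2\delta}/4)$. $\square$

## 7. Proof of Theorem 2

Fix $p\ge1$, take $\delta$ from Proposition 10, and let $\varepsilon=\delta/3$. Put
$$K_j=n^{(1-\varepsilon)^j},\qquad\rho_j=K_j/n,\qquad t_j=1-\rho_j^2,\qquad e_j(k)=\exp\big(-(B^k_{t_j})^2/2\rho_j^2\big).$$

A level $k<n$ is *alive at stage $j\ge1$* if $B^k$ has a zero in $[t_{j-1},t_j]$ and $e_j(k)\ge K_j^{-\varepsilon}$. All levels $k<n$ are alive at stage 0. Define
$$S_j=\frac1{K_j}\sum_{k\text{ alive at stage }j}e_j(k),$$
so that $S_0=1$. We claim that, whenever $K_j$ is large,
$$\mathbb P\big(S_{j+1}<\min(S_j,1)-3K_j^{-\varepsilon/3}\big)\le K_j^{-p}.\tag{12}$$

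Write $K=K_j$, $\eta=K^{-\varepsilon}=\rho_{j+1}/\rho_j$, $\theta=K_{j+1}^{-\varepsilon}=\eta^{1-\varepsilon}$ and $J=[t_j,t_{j+1}]$. Let $\Lambda$ be the shortest initial segment of the levels alive at stage $j$ for which $\sum_\Lambda e_j(k)\ge K\min(S_j,1)$. Then $|\Lambda|\le(K+1)K^\varepsilon\le K^{1+\delta}$. Also $\rho_{j-1}\le\rho_jK^\delta$ for $j\ge1$. So Proposition 10 applies to $\Lambda$ with $\rho=\rho_j$.

Consider the functional
$$F(w)=\Big(e^{-w(t_{j+1})^2/2\rho_{j+1}^2}-\theta\Big)_+\chi(w),\qquad
\chi(w)=\Big[\min\Big(1,\frac{\max_Jw}{\rho_{j+1}},\frac{-\min_Jw}{\rho_{j+1}}\Big)\Big]_+ .$$
Its Lipschitz constant is at most $2/\rho_{j+1}$, and $K_{j+1}S_{j+1}\ge\sum_{k\in\Lambda}F(B^k)$.

We bound its conditional mean. For $k\in\Lambda$ put $x=B^k_{t_j}/\rho_j$, so that $x^2\le2\log(1/\eta)$. Given $\mathcal F_{t_j}$, weight the law by the density $e_{j+1}(k)/(\eta\,e_j(k))$. The path $B^k(t_j+\rho_j^2u)/\rho_j$, $u\le1-\eta^2$, then becomes part of a Brownian bridge from $x$ to 0, which we write as
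$$b_u=(1-u)\big(x+W_{u/(1-u)}\big).$$

If $x+W$ visits both $1$ and $-1$ before time $\eta^{-1}-1$, then $\chi=1$. This fails with probability $O((1+|x|)\sqrt\eta)$.

The variable $N=b_{1-\eta^2}/\eta$ is Gaussian with mean $\eta x$ and variance at most 1. So subtracting $\theta$ causes a relative loss of at most
$$\mathbb E\min(1,\theta e^{N^2/2})\le\theta^{1/2}\,\mathbb Ee^{N^2/4}=O(\theta^{1/2}).$$
Hence, for large $K$,
$$\mathbb E[F(B^k)\mid\mathcal F_{t_j}]\ge(1-\eta^{1/3})\,\eta\,e_j(k).$$

Proposition 10 now shows that, outside an event of probability $K^{-p}$,
$$S_{j+1}\ge(1-\eta^{1/3})\min(S_j,1)-2\eta^{-2}K^{-\delta}.$$
Since $\eta^{-2}K^{-\delta}=\eta$, this proves (12).

Now let $y\le n$ be large, and let $j_*$ be the first index with $K_{j_*}\le y$. Then $K_{j_*}\ge y^{1-\varepsilon}$, and $K_{j-1}\ge2K_j$ for $1\le j\le j_*$. Summing (12) over $j\le j_*$ shows that $S_{j_*+1}\ge\frac12$ outside an event of probability $2y^{-p/2}$. In that case some level $k<n$ has a zero in $[t_{j_*},1]$. Therefore
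$$\mathbb P(n^2G_n>y^2)\le2y^{-p/2}.$$
This is trivial for $y>n$. As $p$ is arbitrary, all moments of $n^2G_n$ are bounded.

The last time record $k<n$ from 0 has $X_k=|B_1-B_{1-G_n}|$. So $Z_n\le\operatorname{osc}(B,1-G_n)$, and by scaling
$$\mathbb P(nZ_n>y)\le\mathbb P(n^2G_n>y)+\mathbb P\big(\operatorname{osc}(B,0)>\sqrt y\big).$$
Thus all moments of $nZ_n$ are bounded too.

The converse bounds follow from (2) by a union bound. The estimate for $\mathbb E\nu(x)$ follows by summing $\mathbb P(\nu(x)>n)=\mathbb P(Z_n\ge x)$ over $n$.

Finally, fix $\sigma\in(0,1)$. By scaling, a given subinterval of $[0,1]$ of length $n^{-2+\sigma}$ contains no zero of the first $n$ levels with probability at most $\mathbb P(G_n>n^{-2+\sigma})$. This decays faster than any power of $n$. A grid and the Borel–Cantelli lemma give the upper bound on the longest gap. For the lower bound, the longest gap is at least $G_n$. Apply Borel–Cantelli to $\mathbb P(G_n\le n^{-2-\sigma})\le n^{-\sigma/2}$ along $n=2^j$, and use monotonicity. $\square$

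## 8. Proof of Theorem 1

**Proof of (1).** By scaling, take $t=1$. Put $\rho=\sqrt{1-s}$ and $K=n\rho$, which we may assume is large. Let $m=\lfloor\frac12\log_2K\rfloor$. By Theorem 2 and Lemma 5, the event
$$\{G_n\le4^{-m}\rho^2\}\cap\mathcal R(n,\rho,4m)$$
has probability $1-O(1/K)$. Proposition 9 then gives $\mathbb P(E(n,s)^c)\le CK^{-c}$ for some $c\in(0,1]$. By Lemma 8,
$$\|\mathbb E[vh^n_1\mid\mathcal B_n]\|_2^2\le\mathbb P(E(n,s)^c)\le CK^{-c}.$$

**The upper bound on $\alpha(n)$.** Take $F$ as in §6, and write $u=u^0$. Every centred $U\in L^2(\mathcal B_n)$ has an Itô representation $U=\int\psi_t\,dB^n_t$, with each $\psi_t$ being $\mathcal B_n$-measurable. So
$$\mathbb E[F(B)U]=\int_0^1\mathbb E[u_th^n_t\psi_t]\,dt.$$
By duality,
$$\|\mathbb E[F(B)\mid\mathcal B_n]-\mathbb EF(B)\|_2^2\le\int_0^1\|\mathbb E[u_th^n_t\mid\mathcal B_n]\|_2^2\,dt .$$
For $t\ge\tau$, write $u_t=(u_t-\bar u_t)+\bar u_t$. Use (10) for the first term, and the estimate just proved with $s=t-\tau$ for the second. The integral is at most $7\tau+C(n\sqrt\tau)^{-c}$. Taking $\tau=1/n$ gives $\alpha(n)\le Cn^{-c/4}$. So both upper bounds hold with $\gamma=c/4$.

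**The lower bound.** The functional
$$F(w)=\tfrac12\min\big(|w_1-w_{1-\rho^2}|,\rho\big)$$
is 1-Lipschitz. Its standard deviation is $c_0\rho$, for an absolute constant $c_0\in(0,1)$. By (c) and (2), $F(B)=F(B^n)$ outside an event of probability $n\rho$. Hence
$$\alpha(n)\ge c_0\rho-\|F(B)-F(B^n)\|_2\ge c_0\rho-\rho\sqrt{n\rho}.$$
Taking $\rho=c_0^2/(4n)$ gives $\alpha(n)\ge c_0^3/(8n)$. $\square$
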